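# Testing primitivity of permutation groups in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a transitive permutation group of degree $n$, given by $d$ generators. Since 1975 the best bound for deciding whether an arbitrary such group is primitive has been Atkinson's $O(dn^2)$. We give a Las Vegas algorithm with expected time $O(dn\log n+n\log^{11}n)$ and a deterministic algorithm with time $d\,n^{3/2+o(1)}$. The main tool turns any generators into expanding generators, using a number of multiplications that does not depend on $|G|$. It also gives nearly linear time recognition of 2-transitive, alternating and symmetric groups, and it refutes the conjecture that map isomorphism has no truly subquadratic algorithm.

## 1. Introduction

Let $G=\langle g_1,\dots,g_d\rangle$ act transitively on a set $X$ of size $n\ge2$. A *block* is a nonempty set $B$ such that every translate $B^g$ equals $B$ or is disjoint from it. A *minimal block* is inclusion-minimal among blocks with at least two points. The group is *primitive* if $X$ is a minimal block.

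### Previous results

Atkinson [A] tests primitivity in time $O(dn^2)$. Beals [Be1] and Schönert and Seress [SS] obtained $O(n\log^3|G|+dn\log|G|)$, which is nearly linear for small-base groups.

In 2025 Beals [Be2] obtained $O(n\log^5n+dn\log^2n)$, except when all primitive actions of $G$ on block systems are large actions built from alternating groups. He also obtained $O(n^{5/3}\log^3n+dn^{4/3}\log n)$ with three exceptional families, one of which contains $\mathrm{Sym}(n)$. He records Atkinson's algorithm as the fastest known for arbitrary groups, and remarks that improving it in the remaining cases seems to require a new idea.

### New results

We work on a word RAM. "With high probability" (w.h.p.) means with failure probability at most $n^{-c}$, or $N^{-c}$ where $N$ is the size parameter, for any constant $c$ fixed in advance.

**Theorem 1.** A minimal block of any transitive group can be found, and hence primitivity decided,

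- (a) by a Las Vegas algorithm in expected time $O(dn\log n+n\log^{11}n)$;
- (b) deterministically in time $d\,n^{3/2+o(1)}$.

The bound in (a) is within a polylogarithmic factor of the input size. Neither part uses the classification of finite simple groups. We have not optimized the exponent 11, and we leave open whether nearly linear time is possible deterministically.

Both parts rest on the following theorem.

**Theorem 2.**

- (a) Given generators $g_1,\dots,g_d$ of any group and an integer $N\ge2$, a randomized procedure outputs a list $A$ of $O(\log^3N)$ elements. It uses an expected $O(d\log N+\log^{11}N)$ multiplications and inversions, and never inspects an element. For each action on at most $N$ points, w.h.p.
$$\sum_{a\in A}|S\triangle S^a|\ge|S|$$
for every subset $S$ of an orbit that contains at most half of that orbit.
- (b) For a transitive group of degree $n$, a deterministic algorithm finds a list $A$ of $n^{o(1)}$ elements with $\sum_{a\in A}|S\triangle S^a|\ge|S|/n^{o(1)}$ whenever $|S|\le n/2$. It takes time $O(dn\log n)+n^{1+o(1)}$ and outputs a straight-line program for $A$ of length $O(d\log n)+n^{o(1)}$.

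Earlier constructions of shallow Schreier trees [BCFS] and random elements [Ba, D] cost a power of $\log|G|$ multiplications, and $\log|G|$ can be of order $n\log n$.

**Corollary 3.** Fix $q$. Given any $G\le\mathrm{Sym}(X)$ and $q$ points, one can compute $O(\log n)$ elements of their pointwise stabilizer that w.h.p. generate a group with the same orbits as that stabilizer. The expected time is $O(dn\log n+n\log^{11}n)$. In the same time one can decide, with one-sided error, whether $G$ is $q$-transitive and whether $G\ge\mathrm{Alt}(n)$.

The known fast tests for $G\ge\mathrm{Alt}(n)$ assume a supply of random elements; see [U].

**Corollary 4.** Simultaneous conjugacy of two transitive $d$-tuples in $\mathrm{Sym}(n)$ can be decided deterministically in time $d\,n^{1+o(1)}$, and by a Las Vegas algorithm in expected time $O(dn\log n+n\log^{11}n)$. In particular, isomorphism of maps of unrestricted genus can be decided deterministically in time $n^{1+o(1)}$.

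The previous bound was $O(n^2\log d/\log n+dn\log n)$, due to Brodnik, Malnič and Požar [BMP]. Kawarabayashi, Mohar, Nedela and Zeman [KMNZ] conjectured that map isomorphism has no $O(n^{2-\varepsilon})$ algorithm.

### The method

We start from the idea of [BMP]. A failed test of one candidate produces a word that is closed at one point. Evaluating this word at *all* points splits the domain, and one continues with the smaller part. Evaluation is the bottleneck, so one shortens the word by precomputing products of generators.

In [BMP] the precomputed products save a logarithmic factor. Theorem 2 chooses them so that the words become polylogarithmically short. Theorem 1(a) then evaluates a few random closed words at all points. Theorem 1(b) uses an analogue of the splitting step for blocks (Lemma 11).

We also borrow Babai's idea of repeatedly adjoining random words [Ba], and Karger's idea of a union bound over small cuts [K]. In our setting small cuts can be very numerous, but they fall into few classes of nearly equal cuts.

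## 2. Notation and quoted results

For $S\subseteq X$, an element $g$ and a list $A$, put
$$\|S\|=\min(|S|,|X\setminus S|),\qquad \delta_g(S)=|S\triangle S^g|,\qquad \beta_A(S)=\sum_{a\in A}\delta_a(S).$$
Then $\beta=\beta_A$ is the cut function of the *Schreier graph*, the multigraph with an edge $\{x,x^a\}$ for each $x\in X$ and $a\in A$. The function $\|S\triangle S'\|$ is a pseudometric, and
$$\delta_{gh}\le\delta_g+\delta_h,\qquad \delta_{g^{-1}}=\delta_g,\qquad |\delta_g(S)-\delta_g(S')|\le2\|S\triangle S'\|. \tag{1}$$

A family of subsets of $X$ is a *$\rho$-basis* if every $S$, or its complement, is a symmetric difference of members $C_1,\dots,C_j$ with $\sum_i\beta(C_i)\le\rho\,\beta(S)$.

Besides Cheeger's inequality, we use five known results.

**(F1)** *Every connected multigraph on $n$ vertices has an $O(\log n)$-basis of size polynomial in the size of the graph.*

Räcke [R] (see [WS, Ch. 15]) gives a distribution on polynomially many trees $T$ on the vertex set such that, for every $S$,
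$$\mathbb E\sum_{e\in T\text{ crossing }S}\beta(C_e)\le O(\log n)\,\beta(S).$$
Here $C_e$ is one side of $T-e$. For each tree, the symmetric difference of the sets in this sum is $S$ or its complement. So the sets $C_e$ form the required basis.

**(F2)** *Given a connected multigraph with $m$ edges, one can find deterministically, in time $m^{1+o(1)}$, a vertex order whose intervals form an $m^{o(1)}$-basis.*

For simple graphs, [GRST, Cor. 1.2] constructs in this time a weighted rooted tree whose leaves are the vertices. The minimum tree cut separating any $S$ from its complement has weight between $\beta(S)$ and $m^{o(1)}\beta(S)$. In particular, an edge with leaf set $C_e$ below it has weight at least $\beta(C_e)$. So the sets $C_e$ form a basis, and they are intervals in depth-first order. For a multigraph, delete loops, subdivide every edge, and restrict the resulting order to the original vertices.

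**(F3)** (Matrix Hoeffding inequality [T].) *The average of $M$ independent, identically distributed symmetric $n\times n$ matrices of norm at most 1 is within $\varepsilon$ of its mean in operator norm, except with probability at most $2ne^{-M\varepsilon^2/32}$.*

**(F4)** (See [Al].) *For some constant degree and every sufficiently large number of vertices, a regular graph with normalized second eigenvalue at most $1/9$ can be constructed in polynomial time.*

**(F5)** [AHT] *The smallest block containing two given points can be found in time $O(dn\log n)$.*

We also need a standard reduction of the number of generators by subproducts (cf. [BCFLS]).

**Lemma 5.** If $G$ acts on at most $N$ points, then w.h.p. $O(\log N)$ random subproducts $g_1^{e_1}\cdots g_d^{e_d}$, with $e_i\in\{0,1\}$, generate a group with the same orbits as $G$. For an explicit action, such subproducts can be found deterministically in time $O(dN\log N)$.

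*Proof.* Let $F$ be generated by the subproducts chosen so far. Its *excess* is the number of $F$-orbits minus the number of $G$-orbits. This is at most the number of $F$-orbits that are not $G$-invariant.

For such an orbit $C$, let $i(C)$ be the last index $i$ with $C^{g_i}\ne C$. Whatever the earlier exponents are, at least one value of $e_{i(C)}$ makes the subproduct move $C$. Later exponents do not affect this. So a random subproduct moves half of these orbits in expectation. Choosing $e_1,e_2,\dots$ in turn, each by majority over the orbits with $i(C)=i$, moves at least half of them and takes time $O(dN)$.

Adjoining an element that moves $j$ orbits lowers the excess by at least $j/2$. Each step therefore multiplies the excess by at most $3/4$, in expectation or deterministically. ∎

## 3. Thick lists

Call $A$ *$(R,\sigma)$-thick* on $X$ if
$$\beta_A(S)\ge\min(\|S\|/R,\ \sigma)\qquad\text{for all }S\subseteq X.$$
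A list generating a transitive group is $(1,1)$-thick. We will raise $\sigma$ to $n$ by appending elements.

**Lemma 6.** Let $A$ be $(R,\sigma)$-thick and fix a $\rho$-basis. For every $S$ there is a symmetric difference $S'$ of at most $\rho\beta(S)/\sigma$ basis members with $\|S\triangle S'\|\le\rho R\beta(S)$.

*Proof.* In the representation of $S$, discard each member with $\beta(C)<\sigma$. By thickness, each discarded member has $\|C\|\le R\beta(C)$. At most $\rho\beta(S)/\sigma$ members remain. ∎

Let $k=|A|$. A *$t$-word* $w$ is built letter by letter: stop with probability $1/(t+1)$, and otherwise append one of the $2k$ letters $a^{\pm1}$, $a\in A$, chosen uniformly. Its expected length is $t$. In an orthogonal representation $\pi$, put
$$L=I-\frac1{2k}\sum_{a\in A}\bigl(\pi(a)+\pi(a)^{-1}\bigr).$$
Summing a geometric series gives
$$\mathbb E\,\pi(w)=(I+tL)^{-1}. \tag{2}$$

**Lemma 7.** Let $A$ be $(R,\sigma)$-thick, let $\Lambda\ge R\sigma$, and let $w$ be a $t$-word with $t=(2k\Lambda/\sigma)^2$. Suppose $m=\min(\|S\|,\Lambda)>0$. Then:

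- (i) $\mathbb E\,\delta_w(S)\ge m/16$.
- (ii) If $\beta(S)\le m/100$, then $\Pr[\delta_w(S)\ge m/100]\ge1/3$.

*Proof.* (i) In $\mathbb R^X$, put $f=1_S$, $h=(I+tL)^{-1}f$ and $D=\langle f,f-h\rangle$. By (2), $\mathbb E\,\delta_w(S)=2D$. Since $f-h=tLh$,
$$D=\|f-h\|_2^2+t\langle h,Lh\rangle.$$
Hence the set $E=\{x:|f(x)-h(x)|\ge1/4\}$ has at most $16D$ points, and
$$\mathcal E:=\sum_{\text{edges }xy}(h(x)-h(y))^2=2k\langle h,Lh\rangle\le 2kD/t.$$

Suppose $D<m/32$, so that $|E|<m/2$. For $\theta\in[1/4,3/4]$, the set $S_\theta=\{h>\theta\}$ agrees with $S$ outside $E$. Thus $\|S_\theta\|\ge m/2$, and
$$\beta(S_\theta)\ge\min\bigl(m/(2R),\sigma\bigr)\ge m\sigma/(2\Lambda).$$
Let $\bar h$ be $h$ clipped to $[1/4,3/4]$. Integrating over $\theta$ gives
$$\sum_{\text{edges }xy}|\bar h(x)-\bar h(y)|\ge\frac{m\sigma}{4\Lambda}. \tag{3}$$

An edge contributing to (3) either meets $E$ or has $|h(x)-h(y)|>1/2$. So at most $2k|E|+4\mathcal E\le40kD$ edges contribute. By Cauchy–Schwarz, the left side of (3) is at most
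$$\sqrt{40kD\cdot\mathcal E}\le\frac{9kD}{\sqrt t}<\frac{9m\sigma}{64\Lambda}.$$
This contradicts (3).

(ii) Put $r=m/100$ and $p=\Pr[\delta_w(S)\ge r]$. Let $p'$ be the probability that some prefix $u$ of $w$ has $\delta_u(S)\ge2r$. On that event write $w=uv$, with $u$ the first such prefix.

Each letter $a$ has $\delta_a(S)\le r$, so $\delta_u(S)\le3r$. Conditional on $u$, the word $v$ is again a $t$-word. By (1),
$$p\ge p'(1-p),\qquad \mathbb E\,\delta_w(S)\le3r+p'\,\mathbb E\,\delta_w(S).$$
If $p<1/3$, then $p'<1/2$ and $\mathbb E\,\delta_w(S)\le6r<m/16$. This contradicts (i). ∎

## 4. Proof of Theorem 2(a)

Let $\rho=O(\log N)$ be an integer valid in (F1) for all graphs on at most $N$ vertices. Let $M=\lceil C\log^2N\rceil$, where $C$ is a large constant. The procedure is as follows.

1. Let $A$ consist of $O(\log N)$ random subproducts.
2. Repeat $\lceil\log_2N\rceil$ times: append $M$ independent $t$-words over the current list, where $t=(2000\rho|A|)^2$.

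Throughout, $|A|=O(\log^3N)$ and $t=O(\log^8N)$. This gives the stated cost.

Fix an orbit $X$. By Lemma 5, w.h.p. the initial list is $(1,1)$-thick on $X$. We claim that one round turns a $(1,\sigma)$-thick list into a $(1,2\sigma)$-thick list w.h.p. A union bound over rounds and orbits then proves the theorem.

Put $\Lambda=1000\rho\sigma$, so that Lemma 7 applies, and let $w_1,\dots,w_M$ be the new words.

*Sets with $\|S\|\le\Lambda$.* Apply (F3) to the symmetrized permutation matrices of the $w_i$. W.h.p. their average is within $1/64$ of its mean. On this event, Lemma 7(i) gives, simultaneously for all such $S$,
$$\frac1M\sum_i\delta_{w_i}(S)\ge\frac{\|S\|}{16}-\frac{2\|S\|}{64}=\frac{\|S\|}{32}.$$
Here we used $\delta_w(S)=2|S|-2\langle1_S,\pi(w)1_S\rangle$ for the smaller side of the cut. Since $M\ge32$, the new list has $\beta(S)\ge\|S\|$.

*Sets with $\|S\|>\Lambda$.* Only those with $\beta_A(S)<2\sigma$ need attention. By (F1) and Lemma 6, each is within distance $2\rho\sigma$ of a symmetric difference of at most $2\rho$ members of a family of size $N^{O(1)}$.

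Group the sets by this symmetric difference. There are $\exp(O(\log^2N))$ groups, each of diameter at most $4\rho\sigma$. Fix one set $S_0$ in each group.

Since $\beta_A(S_0)\le\Lambda/100$, Lemma 7(ii) shows that some $w_i$ has $\delta_{w_i}(S_0)\ge10\rho\sigma$, except with probability $(2/3)^M$. For large $C$ this holds w.h.p. for all groups at once. By (1), every $S$ in the group of $S_0$ then satisfies
$$\delta_{w_i}(S)\ge10\rho\sigma-8\rho\sigma\ge2\sigma .$$
This proves the claim. ∎

The basis appears only in the analysis. We can therefore apply Theorem 2(a) to the action on pairs without constructing that action.

## 5. Proof of Theorem 2(b)

We first replace $t$-words by a short explicit list. We use the derandomized squaring of Rozenman and Vadhan [RV], analyzed through inverse Laplacians in the spirit of [MRSV].

**Lemma 8.** Given a list $A$ of $k$ elements and $t\ge2$, one can construct in time $(kt)^{O(1)}$ a straight-line program for a list $U$ with the following property. For every vector $v$ in every finite-dimensional orthogonal representation of $\langle A\rangle$,
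$$\operatorname*{avg}_{u\in U}\|v-v^u\|_2^2\ge\tfrac15\,\mathbb E\,\|v-v^w\|_2^2,$$
where $w$ is a $t$-word.

*Proof.* We may work orthogonally to the invariant vectors, so that $L$ is positive definite. Let $U_0$ list the $2k$ letters, repeated often enough for (F4) to apply.

Given $U_j$, take three copies of it and $|U_j|$ copies of the identity. Use these elements to label the vertices of a graph from (F4). Let $U_{j+1}$ list the products $ab^{-1}$ over all ordered adjacent pairs $(a,b)$.

Each $U_j$ is closed under inversion. So $L_j=I-\operatorname{avg}_{u\in U_j}\pi(u)$ is symmetric, $0\preceq L_j\preceq2I$, and $L_0=L$. Put $B=\frac34L_j$. The vertex labels average to $I-B$, and the spectral gap gives
$$\langle v,L_{j+1}v\rangle=\tfrac12\operatorname*{avg}_{\text{edges}}\|v^a-v^b\|_2^2\ge\tfrac89\cdot\tfrac12\operatorname*{avg}_{\text{all pairs}}\|v^a-v^b\|_2^2=\tfrac89\langle v,B(2I-B)v\rangle.$$
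By induction each $L_j$ is positive definite. Since $2I-B\succeq\frac12I$,
$$L_{j+1}^{-1}\preceq\tfrac9{16}\bigl(B^{-1}+(2I-B)^{-1}\bigr)\preceq\tfrac34L_j^{-1}+\tfrac98I.$$
For $j=\lceil\log_{4/3}t\rceil$ this gives $L_j^{-1}\preceq5\bigl((tL)^{-1}+I\bigr)$. Hence
$$L_j\succeq\tfrac15\bigl(I-(I+tL)^{-1}\bigr).$$
By (2), $U=U_j$ works. Each step multiplies the size of the list by a constant. ∎

The list $U$ is too long to append at every round, so we select a part whose size does not depend on $k$.

Assume $n$ is large. Fix an integer $\rho=n^{o(1)}$ valid in (F2) for all Schreier graphs with $k\le n$. Put $c=12000$ and
$$Q=2^{\lceil\sqrt{\log_2n\,\cdot\,\log_2(c\rho)}\rceil}=n^{o(1)}.$$

**Claim.** An $(R,\sigma)$-thick list can be made $(R',Q\sigma)$-thick, where $R'=c\rho R$, by appending $(\rho Q\log n)^{O(1)}$ elements. This takes time $n^{1+o(1)}(kR)^{O(1)}$ and adds $(kR'Q)^{O(1)}$ instructions to the program.

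Start from Lemma 5 and apply the Claim $\lceil\log n/\log Q\rceil$ times. Throughout, $k=n^{o(1)}$ and $R\le c\rho Q=n^{o(1)}$. At the end $\sigma\ge n$. So the Claim implies Theorem 2(b).

*Proof of the Claim.* Put $\Lambda=R'Q\sigma$, and compute $U$ for $t=(2k\Lambda/\sigma)^2$. Order $X$ by (F2). There is an integer $q=O(\rho Q\log n)$ with the following property. For any symmetric difference $S'$ of at most $\rho Q$ intervals, $X$ splits into at most $q$ dyadic intervals, each inside or outside $S'$.

*Selection.* For dyadic intervals $I,J$ put
$$z_u(I,J)=\min(|I^u\cap J|,\Lambda)/\Lambda\in[0,1].$$
Each vector $z_u$ has $O(n\log^2n)$ nonzero coordinates and can be computed in nearly linear time. Let $p$ be the number of coordinates that are nonzero for some $u\in U$. Note that $p=O(n^2)$.

Put $\eta=1/(cQq^2)$, $y_u=z_u-\operatorname{avg}_Uz$ and $M=\lceil4\eta^{-2}\ln p\rceil$. Build a list $W$ of $M$ elements of $U$, greedily minimizing the sum over these $p$ coordinates
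$$\sum_{(I,J)}\ \prod_{u\in W}\Bigl(1-\frac\eta2\,y_u(I,J)\Bigr).$$
A uniformly random next element preserves this sum in expectation, so the sum stays at most $p$.

Now use $\ln(1-x)\ge-x-x^2$ for $|x|\le1/2$. In each coordinate it gives $-\frac\eta2\sum_Wy_u-M\eta^2/4\le\ln p$. Therefore
$$\operatorname{avg}_Wz\ge\operatorname{avg}_Uz-\eta\quad\text{in every coordinate.} \tag{4}$$
The selection takes $O(M|U|p)$ operations on rationals with $n^{o(1)}$ bits, and $p=O(|U|\,n\log^2n)$. This is within the time bound. We append $W$.

*Correctness.* Let $m=\min(\|S\|,\Lambda)$. The new list must satisfy $\beta(S)\ge m/R'$, so suppose $\beta_A(S)<m/R'$. Thickness then forces $\beta_A(S)\ge\sigma$, and hence $m>R'\sigma=\Lambda/Q$.

Choose unit vectors $e_0,e_1\in\mathbb R^2$ with inner product $e^{-1/m}$. Let the group permute the factors of $(\mathbb R^2)^{\otimes X}$, and put $v=\bigotimes_xe_{1_S(x)}$. Then
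$$\|v-v^g\|_2^2=2\bigl(1-e^{-\delta_g(S)/m}\bigr).$$
Since $\min(x,1)\ge1-e^{-x}$, Lemmas 8 and 7(ii) give
$$\operatorname{avg}_U\min(\delta_u(S),m)\ge\frac m{15}\bigl(1-e^{-1/100}\bigr)\ge\frac{6m}c.$$

By Lemma 6 there is a symmetric difference $S'$ of at most $\rho Q$ intervals with $\|S\triangle S'\|\le m/c$. By (1),
$$\operatorname{avg}_U\min(\delta_u(S'),\Lambda)\ge4m/c.$$

Now $\delta_u(S')=\sum|I^u\cap J|$, where the sum is over at most $q^2$ ordered pairs of dyadic intervals on opposite sides of $S'$. Summing over the same pairs,
$$\min(\delta_u(S'),\Lambda)\le\Lambda\sum z_u(I,J)\le\delta_u(S').$$
So (4) yields
$$\operatorname{avg}_W\delta_u(S')\ge4m/c-q^2\eta\Lambda\ge3m/c.$$
By (1) again, some $u\in W$ has $\delta_u(S)\ge m/c\ge m/R'$. ∎

## 6. Short transversals and stabilizer orbits

Suppose $|A|=k$ and $\beta_A(S)\ge\|S\|/R$ for all $S$. A ball with at most $n/2$ points grows by a factor of at least $1+1/(2kR)$ in one step. The Schreier graph therefore has diameter $O(kR\log n)$.

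Breadth-first search from any point $\omega$ thus gives a *short transversal*: words $t_x$ over $A$ with $\omega^{t_x}=x$. Their length is at most $\ell$, where $\ell=O(\log^4n)$ under Theorem 2(a) and $\ell=n^{o(1)}$ under Theorem 2(b). In the randomized case we check this bound and repeat on failure.

**Proof of Corollary 3.** Call a random element $w$ of a group $F\le\mathrm{Sym}(X)$ *$j$-uniform* if, for every $\mathbf x\in X^j$, the image $\mathbf x^w$ is within total variation distance $1/6$ of uniform on the orbit $\mathbf x^F$.

*A sampler for $G$.* Apply Theorem 2(a) with $N=n^{q+1}$ to the action on $X^{q+1}$. Each multiplication is performed on $X$ and takes time $O(n)$. W.h.p. the Schreier graph on every orbit has conductance at least $1/(2k)$. By Cheeger's inequality, a lazy random word over $A$ of length $O(k^2\log N)=O(\log^7n)$ is then $(q+1)$-uniform.

*From a sampler to orbits.* W.h.p., $O(\log n)$ independent 1-uniform elements of $F$ generate a group with the same orbits as $F$. Indeed, suppose an $F$-orbit is currently split into $s$ orbits. At least $s-1$ of these have at most half its size. The next sample moves each of them with probability at least $1/2-1/6=1/3$. As in Lemma 5, the expected excess is multiplied by at most $5/6$.

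*Passing to a stabilizer.* Suppose we can sample $j$-uniform elements $w$ of $F$, where $j\ge2$. Take the generators from the previous paragraph and apply Theorem 2(a) to obtain a short transversal for $\omega^F$. Form the closed word
$$w'=w\,t_{\omega^w}^{-1}\in F_\omega .$$
For each $\mathbf y\in X^{j-1}$, the map $(x,\mathbf z)\mapsto\mathbf z^{t_x^{-1}}$ sends the uniform distribution on $(\omega,\mathbf y)^F$ to the uniform distribution on $\mathbf y^{F_\omega}$. Applying a map cannot increase total variation distance, so $w'$ is $(j-1)$-uniform for $F_\omega$. If an earlier failure leaves $t_{\omega^w}$ undefined, we put $w'=1$.

Do this $q$ times and draw $O(\log n)$ final samples. Each sample costs $O(\log^7n)$ multiplications and always lies in the stabilizer.

The group is $q$-transitive exactly when, for each $i<q$, the stabilizer of the first $i$ points is transitive on the other points. A positive answer is thus always correct. For $n\ge8$, the classification of finite simple groups implies that $G\ge\mathrm{Alt}(n)$ if and only if $G$ is 6-transitive [C]. ∎

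## 7. Primitivity

Fix $\omega\in X$ and a short transversal $(t_x)$ with words of length at most $\ell$. The next lemma is a version of the candidate search of Schönert and Seress [SS].

**Lemma 9.** Given $s$ generators of a subgroup $H\le G_\omega$, one can find in time $O((s+\ell)n\log n)$ a point $\lambda\ne\omega$, the orbit $\Delta=\omega^{\langle H,t_\lambda\rangle}$, and a set $Y\subseteq X\setminus\{\omega\}$ such that:

- (i) every block containing $\omega$ and another point of $\Delta$ contains $\Delta$;
- (ii) every block properly containing $\{\omega\}$ meets $Y$, and $|Y|\le n/(|\Delta|-1)$.

*Proof.* We maintain a partition of $X\setminus\{\omega\}$ into classes, initially singletons, with representatives $\lambda(C)\in C$. The invariant is that every block containing $\omega$ and meeting $C$ contains $\lambda(C)$.

Take a smallest class $C$ and put $\lambda=\lambda(C)$. A block containing $\omega$ and $\lambda$ is invariant under $H$ and $t_\lambda$, so it contains $\omega^{\langle H,t_\lambda\rangle}$. Explore this orbit, stopping at the first point outside $C\cup\{\omega\}$.

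If such a point is found, it lies in another class $C'$. Merge $C$ into $C'$, keep $\lambda(C')$, and repeat. The invariant is preserved.

Otherwise output $\lambda$, the orbit $\Delta\subseteq C\cup\{\omega\}$, and the set $Y$ of all representatives. Every class has at least $|\Delta|-1$ points, so (i) and (ii) follow from the invariant.

A step costs $O(|C|(s+\ell)+\log n)$. Each point lies in the smaller of two merged classes at most $\log_2n$ times. ∎

**Proof of Theorem 1(a).** Compute a short transversal. Obtain $H\le G_\omega$ from Corollary 3, and run Lemma 9. Use (F5) to test whether $\Delta$ equals the smallest block containing $\omega$ and $\lambda$. If so, output $\Delta$, which is a minimal block by Lemma 9(i). Otherwise start again.

W.h.p. $H$ has the same orbits as $G_\omega$. In that case $\Delta$ is invariant under $G_\omega$ and $t_\lambda$, so $\Delta=\omega^{\langle G_\omega,t_\lambda\rangle}$. The orbit of $\omega$ under a subgroup containing $G_\omega$ is a block, so the test succeeds.

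The expected number of trials is $O(1)$, and each takes expected time $O(dn\log n+n\log^{11}n)$. ∎

For the deterministic algorithm, we first turn a failed test into a closed word. This step occurs in [SS], and Theorem 2(b) makes it fast for all groups.

**Lemma 10.** Let $\Delta$ come from Lemma 9, with $s=O(\log n)$. In deterministic time $d\,n^{1+o(1)}$ one can either verify that $\Delta$ is a block or find $h\in G_\omega$ with $\Delta^h\ne\Delta$.

*Proof.* Search the translates of $\Delta$ breadth first, using the $g_i$, the list $A$ from Theorem 2(b), and its inverses. Store a translate if it is disjoint from all stored ones. Ignore it if it equals a stored one. Otherwise stop with a *conflict*. The stored sets are disjoint, so this takes time $O((d+|A|)n)$. If there is no conflict, $\Delta$ is a block.

If the search processes all depths below $\ell$ without conflict, it has stored every $\Delta^{t_x}$, and these sets cover $X$. So no stored translate has depth above $\ell$. A conflict therefore gives a word $g$ of length at most $2\ell+1$ such that $\Delta^g$ meets $\Delta$ but differs from it.

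Choose $x\in\Delta$ with $x^g\in\Delta$. Apply Theorem 2(b) to the transitive action of $K=\langle H,t_\lambda\rangle$ on $\Delta$, and evaluate the resulting program on all of $X$. In time $n^{1+o(1)}$ this gives $u,v\in K$ with $\omega^u=x$ and $\omega^v=x^g$. Then $h=ugv^{-1}$ fixes $\omega$ and moves $\Delta$. ∎

The next lemma is the splitting step for blocks. When $H=1$, it uses the same partition into moved and fixed points as [BMP].

**Lemma 11.** Let $H\le G$ and $h\in G$, and put $Z=\{y:y^h\notin y^H\}$.

- (i) If $x\in Z$, every block properly containing $\{x^h\}$ meets $(Z^h\cup x^H)\setminus\{x^h\}$.
- (ii) The potential $\Phi(H)=\sum_{y\in X}\log_2|y^H|$ satisfies $\Phi(\langle H,h\rangle)\ge\Phi(H)+|Z|/2$.

*Proof.* (i) Write the block as $B^h$, where the block $B$ contains $x$ and some $y\ne x$. If $y\in Z$, then $y^h$ is the required point. Otherwise $y^h=y^u$ for some $u\in H$. Then $B^u=B^h$, so $x^u\in B^h$. Finally $x^u\ne x^h$, because $x\in Z$.

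(ii) For $y\in Z$, the points $y$ and $y^h$ lie in distinct $H$-orbits that merge. So the orbit of at least one of these two points at least doubles. Each point arises in this way from at most two choices of $y$. ∎

**Proof of Theorem 1(b).** Call $(z,Y)$ a *shortlist* if $z\notin Y$, $|Y|\le2\sqrt n+1$, and every block properly containing $\{z\}$ meets $Y$. Given a shortlist, apply (F5) to $\{z,y\}$ for each $y\in Y$. The smallest resulting block is minimal, and this takes time $O(dn^{3/2}\log n)$.

Compute a short transversal by Theorem 2(b). Start with $H=1$ and repeat the following round.

1. Run Lemma 9. If $|\Delta|>\sqrt n+1$, then $(\omega,Y)$ is a shortlist, and we finish.
2. Run Lemma 10. If $\Delta$ is a block, it is minimal by Lemma 9(i), and we output it. Otherwise we have $h\in G_\omega$ and a point $x\in\Delta$ with $x^h\notin\Delta$.
3. Compute $Z$. Since $x^H\subseteq\Delta$, we have $x\in Z$ and $|x^H|\le\sqrt n+1$. If $|Z|\le\sqrt n$, Lemma 11(i) gives a shortlist at $x^h$, and we finish.
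4. Use Lemma 5 to replace $H$ by a subgroup of $\langle H,h\rangle$ with $O(\log n)$ generators and the same orbits as $\langle H,h\rangle$.

By Lemma 11(ii), each completed round raises $\Phi$ by at least $\sqrt n/2$. Since $0\le\Phi\le n\log_2n$, there are $O(\sqrt n\log n)$ rounds. Each takes time $d\,n^{1+o(1)}$. ∎

## 8. Proof of Corollary 4

Let $a$ and $b$ be the two tuples. Apply Theorem 2 to $a$, evaluate the same program on $b$, and append the outputs to the respective tuples. This does not change the set of conjugating bijections. The Schreier graph of $a$ now has diameter at most $\ell$, with $\ell$ as in Section 6. We run the halving algorithm of [BMP].

Maintain nonempty sets $V,V'$ of equal size such that every conjugating bijection maps $V$ onto $V'$. Initially both are $X$. Choose $v\in V$ and $v'\in V'$. Take words $u_x$ of length at most $\ell$ with $v^{u_x(a)}=x$, and define $\varphi(x)=(v')^{u_x(b)}$.

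Suppose $\varphi(x^{a_i})=\varphi(x)^{b_i}$ for all $x$ and $i$. Then $\varphi$ is onto by transitivity, so it is a conjugating bijection.

Otherwise a violated equation gives a word of length at most $2\ell+1$ that fixes $v$ under $a$ and moves $v'$ under $b$. Split $V$ and $V'$ into the points fixed and moved by this word. If the corresponding sizes differ, reject. If they agree, both parts are nonempty, and we keep the smaller corresponding pair.

There are $O(\log n)$ rounds, each costing $O((d+|A|+\ell)n)$. This gives both bounds.

Finally, a connected map is specified by three involutions acting transitively on its flags. Isomorphism of maps is simultaneous conjugacy of these triples [KMNZ]. ∎
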